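\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\stmt}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\topic}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection. #1.} }
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{Murphy's Law for Lie algebras and algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

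\begin{abstract}
Which singularities can the Jacobi identity produce? We show that it produces all of them: every singularity type of finite type over $\Z$ occurs on the scheme of $n$-dimensional Lie algebras, for some $n$.

More precisely, every affine scheme of finite type over $\Z$ is the orbit space of an open part of that scheme. No auxiliary parameters are needed and no prime is excluded. The Lie algebras involved are solvable, have trivial center, and have only inner derivations. The same deformation spaces occur for smooth connected affine groups, for restricted Lie algebras in characteristic $p$, and for perfect Lie algebras in characteristic $0$.

It follows that a rigid Lie algebra can have any Artin local $\overline\Q$-algebra as its deformation ring, and any number field as its smallest field of definition, and that the variety of Lie algebras has components that are not unirational. The proof attaches a Lie algebra to a configuration of points and lines, in such a way that the Jacobi identity expresses incidence.
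\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\cL_n$ be the closed subscheme of $\Hom(\Lambda^2\Z^n,\Z^n)$ cut out by the Jacobi identity. The orbits of $\GL_n$ on it are the isomorphism classes of $n$-dimensional Lie algebras. Following Vakil \cite{V}, two pointed schemes have the same {\em singularity type} if a chain of smooth pointed morphisms, in either direction, joins them. A collection of moduli spaces satisfies {\em Murphy's Law} if it exhibits every singularity type of finite type over $\Z$.

We will prove something more exact. Call a family of objects over a scheme $S$ {\em universal at every point} if the following holds. For each Artin local ring $A$ with residue field $k$, and each $s\in S(k)$, pullback is a bijection from the lifts of $s$ in $S(A)$ to the isomorphism classes of deformations over $A$ of the fiber at $s$.

\stmt{Main Theorem}\label{main}
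{\em Let $S$ be an affine scheme of finite type over $\Z$. There are families of the following kinds that are universal at every point.
\begin{enumerate}
\item[{\bf L1a.}] Lie algebras over $S$. The fibers are solvable, with trivial center and only inner derivations, and their derived algebras are nilpotent of class $3$.
\item[{\bf L2.}] Smooth affine group schemes over $S$, with connected solvable fibers.
\item[{\bf L3.}] Restricted Lie algebras over $S_{\F_p}$ (where $A$ ranges over $\F_p$-algebras).
\item[{\bf L4.}] Perfect Lie algebras over $S_\Q$.
\end{enumerate}
The first family also has the following global property.
\begin{enumerate}
\item[{\bf L1b.}] Let $n$ be its rank. The $\GL_n$-translates of its members form an open subscheme $U\subset\cL_n$, and there is a smooth surjective invariant morphism $\pi:U\to S$ whose geometric fibers are single orbits.
\end{enumerate}
In particular, the schemes $\cL_n$ satisfy Murphy's Law.}
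\medskip

Recall that a Lie algebra over an algebraically closed field is {\em rigid} if its orbit is open.

\stmt{Corollary}\label{cor}
{\em
\begin{enumerate}
\item[(a)] Every Artin local $\overline\Q$-algebra is the universal deformation ring of a rigid Lie algebra over $\overline\Q$.
\item[(b)] For every number field $K\subset\C$, there is a complex Lie algebra $\fg$ with $H^2(\fg,\fg)=0$ that is defined over a subfield $F\subset\C$ if and only if $F\supset K$.
\item[(c)] Every variety over $\overline\Q$ is dominated by an irreducible component of some $(\cL_n)_{\overline\Q}$. In particular, some components are not unirational.
\item[(d)] For every prime $p$ and every $m\ge1$, there are a Lie algebra and a smooth connected affine group over $\F_p$ that lift to $\Z/p^m$, but to no Artin local ring in which $p^m\ne0$.
\end{enumerate}}

\begin{proof}
For (a), the algebra is defined over a number field, so it is the local ring of an isolated point of some $S_{\overline\Q}$. The fiber of $\pi$ over that point is an open orbit. For (b), take $S=\Spec\mathcal O_K$. The group $H^2$ classifies first-order deformations, so it vanishes. A model over $F$ is an $F$-point of $U$, and its image under $\pi$ shows that $K\subset F$. For (c), choose $S$ so that a component $Z$ of $S_{\overline\Q}$ is an affine open subset of the variety. Then $\pi^{-1}(Z)$ is irreducible and dense in a component of $(\cL_n)_{\overline\Q}$. For (d), take $S=\Spec\Z/p^m$.
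\end{proof}

\topic{Philosophy}
Semisimple Lie algebras in characteristic $0$ do not deform, and reductive groups are defined over $\Z$. One might hope that some of this good behavior survives for Lie algebras with a large torus and no outer derivations. Our examples have both properties. They resemble Borel subalgebras of $\mathfrak{pgl}_r$: all root spaces are lines, except for one of dimension $3$.

That one root space is enough. Brackets landing in it mark points of a projective plane, and brackets leaving it mark lines. The Jacobi identity then says that certain points lie on certain lines. The main work is to show that the Lie algebra has no deformations other than those of this configuration.

\topic{Notation}
Rings are commutative unless they are called associative algebras. A local ring $A$ has maximal ideal $\fm$ and residue field $k$. Brackets and cochains are alternating, also in characteristic $2$. A deformation over $A$ is flat, and comes with an identification of its special fiber. We write $X(s)$ for the pullback of an object $X$ along $s\in S(A)$.

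\section{History, and some questions}

\topic{Lie algebras}
The local study of $\cL_n$ goes back to Nijenhuis and Richardson \cite{NR}, who showed that $H^2(\fg,\fg)=0$ implies rigidity. Richardson \cite{R} found rigid Lie algebras with $H^2\neq0$, so $\cL_n$ can be nonreduced. Carles \cite{C} studied rigid solvable algebras in characteristic $0$ by reducing to brackets invariant under a torus. We use the same kind of reduction in Proposition~\ref{lift}. Carles and M\'arquez \cite{CM} computed obstructions and local rings in further examples, and Ancochea and Goze \cite{AG} found rigid Lie algebras that are not defined over $\Q$. The components of $\cL_n$ for small $n$ were determined in \cite{CD,KN}. In arbitrary characteristic, Leger and Luks \cite{LL} used weights to prove cohomology vanishing for algebras resembling Borel subalgebras.

These results give particular singularities and particular fields. As far as I know, it was not known which ones can occur. Theorem~\ref{main} shows that the only restriction is the obvious one, that $\cL_n$ is of finite type over $\Z$.

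\topic{Groups}
Oort and Mumford \cite{OM} observed that a noncommutative finite group scheme need not lift to characteristic $0$. Part {\bf L2} shows that, already for smooth connected groups, the set of Artin rings to which a group lifts can be prescribed by arbitrary equations.

\topic{Universality theorems}
The encoding of arithmetic by incidence is due to von Staudt, and underlies Mn\"ev's theorem \cite{M}. Scheme-theoretic versions were proved by Kapovich and Millson \cite{KM}, Lafforgue \cite{La}, and Lee and Vakil \cite{LV}. Vakil \cite{V} carried incidence schemes to many moduli spaces by means of smooth morphisms, and that is our strategy as well. Like Kapovich and Millson, we impose only closed incidence conditions, which is what removes the auxiliary parameters. For modules over a {\em fixed} associative algebra, there are related realization theorems in \cite{HZ,Re}.

\topic{Questions}
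Our argument needs a torus or a Levi factor, so it says nothing about nilpotent Lie algebras. Does the scheme of nilpotent Lie algebras of class at most $3$ satisfy Murphy's Law? Which deformation rings occur for finite flat group schemes in mixed characteristic? Which occur for simple Lie algebras in characteristics $2$ and $3$?

\section{The raw material: von Staudt's constructions}

A vector or covector with three coordinates is {\em unimodular} if its coordinates generate the unit ideal. Two of them are {\em independent} if their cross product is unimodular. Over a local ring, a unimodular covector that kills two independent vectors is a unit multiple of their cross product, and dually. The {\em standard frame} is
$$p_1=(1,0,0),\quad p_2=(0,1,0),\quad p_3=(0,0,1),\quad p_4=(1,1,1).$$
An endomorphism with these four eigenvectors is a scalar.

For the rest of the paper, fix $S=\Spec B$, nonempty and of finite type over $\Z$. We include a proof of the following variant of the results just cited, because we need its exact form.

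\stmt{Proposition}\label{staudt}
{\em There are finite sets $I\supset\{1,2,3,4\}$ and $J$, a subset $R\subset I\times J$, unimodular vectors $p_i\in B^3$ $(i\in I)$ extending the standard frame, and unimodular covectors $\ell_j$ $(j\in J)$, such that $\ell_j(p_i)=0$ for $(i,j)\in R$ and the following hold.
\begin{enumerate}
\item[(a)] For each $j$, the $\ell_{j'}$ with $j'\ne j$ generate $(B^3)^\vee$.
\item[(b)] The ring $B$ is generated by elements $u$ for which $(u,u,1)$ is one of the $p_i$.
\item[(c)] If permutations $\sigma$ of $I$ and $\tau$ of $J$ together preserve $R$, then $p_{\sigma(i)}$ is a unit multiple of $p_i$ for every $i$.
\item[(d)] Let $A$ be local, $\fa\subset\fm$ an ideal, and $s\in S(A/\fa)$. Let $p'_i$ and $\ell'_j$ be lifts to $A$ of $p_i(s)$ and $\ell_j(s)$, such that $p_1',\dots,p_4'$ is the standard frame and $\ell_j'(p_i')=0$ for $(i,j)\in R$. Then $s$ has a lift $\tilde s\in S(A)$ such that $p_i'$ and $\ell_j'$ are multiples of $p_i(\tilde s)$ and $\ell_j(\tilde s)$ by elements of $1+\fa$.
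\end{enumerate}}

\begin{proof}
Present $B$ by finitely many generators and relations of the form
$$r=mu+b,$$
where each of $r,m,u,b$ is a generator, $0$ or $1$. To do so, write each equation of $B$ as an equality of two polynomials with nonnegative coefficients, and name each intermediate result in their evaluation.

We now list points and lines in coordinates $(x,y,z)$. Whenever an item is introduced as the join or the meet of two earlier ones, we put the two resulting incidences into $R$. Begin with the standard frame, the join $z=0$ of $p_1,p_2$, and the join $x=y$ of $p_3,p_4$. For each generator $u$, add the point $(u,u,1)$ and declare it incident with $x=y$. For $u=0,1$, this point is $p_3$, $p_4$ respectively. In all cases, add its joins $x=uz$ with $p_2$ and $y=uz$ with $p_1$. For each relation $r=mu+b$, add in turn
\begin{itemize}
\item $(1,m,1)$, the meet of $x=z$ and $y=mz$;
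\item $y=mx$, the join of this point and $p_3$;
\item $(1,m,0)$, the meet of this line and $z=0$;
\item $(0,b,1)$, the meet of $x=0$ and $y=bz$;
\item $y=mx+bz$, the join of the last two points;
\item $(u,r,1)$, the meet of $x=uz$ and $y=rz$.
\end{itemize}
Then declare the last point incident with the last line. This incidence is the equation $r=mu+b$. Finally, list each of the three coordinate lines a second time, as the same join. Items with different labels are allowed to coincide. Properties (a) and (b) now hold.

In every join or meet, the cross product has a coordinate equal to $\pm1$, whatever the values of the generators. This gives (d). Indeed, the point $p'$ attached to a generator $u$ lies on $x=y$ and has invertible last coordinate, so it is a unit multiple of $(u',u',1)$, for some $u'\in A$ lifting $u(s)$. The remaining items are then determined up to units, one after another. The declared incidences say that the $u'$ satisfy the relations of $B$. The units lie in $1+\fa$, as one sees by reducing modulo $\fa$.

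It remains to arrange (c). Call two elements of $I$ {\em twins} if $R$ relates them to the same lines. Every point is related to two independent lines, so twins have the same vector up to a unit. For the same reason, adding a new twin of a point does not affect (d). Add twins until the twin classes have pairwise different sizes. Then $\sigma$ preserves each class.
\end{proof}

\section{The Lie algebra of a configuration: proof of {\bf L1}}

\topic{The construction}\label{construction}
Let $\Omega=\{o\}\sqcup I\sqcup\{w\}\sqcup J$, partially ordered by $o<i<w<j$ for $i\in I$ and $j\in J$. Define a free $B$-module $N=\bigoplus_{x<y}N_{xy}$ by
$$N_{oi}=Ba_i,\quad N_{iw}=Bb_i,\quad N_{ow}=V=B^3,$$
$$N_{wj}=Bc_j,\quad N_{oj}=Bd_j,\quad N_{ij}=Be_{ij}.$$
Here $e_{ij}$ is a basis element if $(i,j)\notin R$, and $e_{ij}=0$ if $(i,j)\in R$. Define products $N_{xy}\times N_{yz}\to N_{xz}$ by
\begin{equation}\label{products}
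a_ib_i=p_i,\qquad b_ic_j=e_{ij},\qquad vc_j=\ell_j(v)d_j,\qquad a_ie_{ij}=\ell_j(p_i)d_j
\end{equation}
for $v\in V$, and let all other products be zero. The only associativity condition is $(a_ib_i)c_j=a_i(b_ic_j)$. It holds because $\ell_j(p_i)=0$ for $(i,j)\in R$. Note that $N^3\ne0$ and $N^4=0$.

Adjoin orthogonal idempotents $1_x$ $(x\in\Omega)$, with $N_{xy}=1_xN1_y$, to obtain a unital associative algebra $E=B^\Omega\oplus N$. Our Lie algebra is
$$\fg=E/B\cdot1=\ft\oplus N,\qquad \ft=B^\Omega/B\cdot1,$$
with the commutator bracket. Let $n$ be its rank.

Let $Q\subset\Z^\Omega$ be the lattice of vectors with coordinate sum $0$, so that $\ft=\Hom(Q,B)$. The algebra $\fg$ is graded by $Q$: the summand $\ft$ has degree $0$, and $N_{xy}$ has degree $\alpha_{xy}=\epsilon_x-\epsilon_y$. An element $h\in\ft$ acts in degree $\lambda$ by the scalar $\lambda(h)$. We call $\alpha_{xy}$ a {\em root} if $N_{xy}\ne0$. The roots generate $Q$, and no two of them add up to $0$. They remain distinct and nonzero in $Q\otimes k$ for every field $k$.

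We begin with deformations that preserve the grading.

\stmt{Lemma}\label{graded}
{\em Let $A$ be a local ring.
\begin{enumerate}
\item[(a)] Let $\fa\subset\fm$ be an ideal and $s\in S(A/\fa)$. A $Q$-graded Lie bracket over $A$ lifting that of $N(s)$ is carried to that of $N(\tilde s)$, for some lift $\tilde s\in S(A)$, by a graded change of basis congruent to $1$ modulo $\fa$.
\item[(b)] For $s\in S(A)$, every degree $0$ derivation of the Lie algebra $N(s)$ is $\ad h$ for a unique $h\in\ft(s)$.
\end{enumerate}}

\begin{proof}
(a) Because of the grading, only brackets of the four kinds in \eqref{products} can be nonzero. Define $p_i'$ and $\ell_j'$ by $[a_i,b_i]=p_i'$ and $[v,c_j]=\ell_j'(v)d_j$. After rescaling $b_1,b_2,b_3$ and changing the basis of $V$, we may assume that $p_1',\dots,p_4'$ is the standard frame. Since $[a_i,c_j]=0$, the Jacobi identity gives
\begin{equation}\label{jacobi}
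[a_i,[b_i,c_j]]=\ell_j'(p_i')\,d_j.
\end{equation}
If $(i,j)\in R$ then $[b_i,c_j]=0$, so $\ell_j'(p_i')=0$. Proposition~\ref{staudt}(d) now provides $\tilde s$. Rescale the $b_i$ and $d_j$ so that $p_i'=p_i(\tilde s)$ and $\ell_j'=\ell_j(\tilde s)$. Then replace $e_{ij}$ by $[b_i,c_j]$ for $(i,j)\notin R$. By \eqref{jacobi}, the brackets are given by \eqref{products}. Each change was congruent to $1$ modulo $\fa$.

(b) The derivation multiplies $a_i,b_i,c_j$ by scalars, say $\xi_i,\eta_i,\zeta_j$. So $p_i$ is an eigenvector with eigenvalue $\xi_i+\eta_i$. The standard frame shows that the derivation is a scalar on $V$, and hence $\xi_i+\eta_i$ does not depend on $i$. There is therefore a unique $h$ acting on $a_i,b_i,c_j$ by the same scalars. These elements generate $N(s)$.
\end{proof}

Next we show that there are no other deformations. In characteristic $2$ this takes an argument, because $\ft$ cannot distinguish a degree from its negative.

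\stmt{Proposition}\label{vanishing}
{\em Let $k$ be a field and $s\in S(k)$. For $q\le2$, the cohomology $H^q(\fg(s),\fg(s))$ is concentrated in degree $0\in Q$.}

\begin{proof}
Fix $\lambda\in Q\setminus\{0\}$. An element $h\in\ft(s)$ acts on cochains of degree $\lambda$ by $\lambda(h)$, and by Cartan's formula this action is null-homotopic. So we may assume that $k$ has characteristic $p>0$ and $\lambda\in pQ$. If there is a nonzero $q$-cochain of degree $\lambda$, then
$$\lambda=\gamma-\alpha-\beta,$$
where each of $\alpha,\beta,\gamma$ is a root or $0$, and $\gamma$ is the degree of the output. The $\ell^1$-norm of $\lambda$ in $\Z^\Omega$ is at most $6$ and at least $2p$, so $p\le3$. If $p=3$, then $\lambda=3(\epsilon_x-\epsilon_y)$. This forces $\alpha$ and $\gamma$ to be opposite roots, which is impossible.

Suppose $p=2$, and regard roots as edges of a graph on $\Omega$. The congruence $\alpha+\beta+\gamma\equiv0$ leaves two possibilities with $\lambda\ne0$. In the first, $\gamma=0$ and $\alpha=\beta$. As cochains are alternating, this requires $\alpha=\alpha_{ow}$. In the second, the three edges form a triangle $x<y<z$, and the cochain has a component
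$$N_{xy}\times N_{xz}\to N_{yz}\quad(\lambda=-2\alpha_{xy})$$
or
$$N_{yz}\times N_{xz}\to N_{xy}\quad(\lambda=-2\alpha_{yz}).$$
In particular $q=2$ and $\lambda=-2\alpha_{xy}$ for a root $\alpha_{xy}\neq\alpha_{oj}$.

We show that every cocycle $\phi$ of such a degree is zero. In each case we list the values of $\phi$ that can be nonzero. We then apply the cocycle identity
$$\sum_{\text{cyclic}}\bigl([f,\phi(g,h)]+\phi(f,[g,h])\bigr)=0$$
to suitable triples $(f,g,h)$. Below $v,v'\in V$. Note that the $p_{i'}$ with $i'\ne i$ span $V$.

{\em Case $\alpha_{oi}$.} The values are $\phi(a_i,v)\in kb_i$ and $\phi(a_i,d_j)\in ke_{ij}$. For $i'\ne i$, the triple $(a_i,a_{i'},b_{i'})$ gives $\phi(a_i,p_{i'})=0$, so $\phi(a_i,V)=0$. Then $(a_i,v,c_j)$ gives $\ell_j(v)\phi(a_i,d_j)=0$.

{\em Case $\alpha_{iw}$.} The values are $\phi(b_i,v)\in ka_i$ and $\phi(b_i,e_{ij})\in kc_j$. For $i'\ne i$, the triple $(b_i,a_{i'},b_{i'})$ gives $\phi(b_i,p_{i'})=0$, so $\phi(b_i,V)=0$. Then $(b_i,e_{ij},v)$ gives $[v,\phi(b_i,e_{ij})]=0$ for all $v$, and $\ell_j\ne0$.

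{\em Case $\alpha_{ow}$.} The values are $\phi(v,v')\in\ft(s)$ and $\phi(v,d_j)\in kc_j$. The triple $(v,a_i,b_i)$ gives $\phi(v,p_i)=0$, so $\phi(V,V)=0$. Since $\ell_j\ne0$, there is an $i$ with $(i,j)\notin R$. The triple $(v,d_j,b_i)$ gives $[b_i,\phi(v,d_j)]=0$, and $e_{ij}\ne0$.

{\em Case $\alpha_{wj}$.} The values are $\phi(c_j,d_j)\in V$ and $\phi(c_j,e_{ij})\in kb_i$. For $j'\ne j$, the triple $(c_j,d_j,c_{j'})$ shows that $\ell_{j'}$ kills $\phi(c_j,d_j)$. So this vector is zero, by Proposition~\ref{staudt}(a). Then $(c_j,e_{ij},a_i)$ gives $[a_i,\phi(c_j,e_{ij})]=0$, and $p_i\ne0$.

{\em Case $\alpha_{ij}$.} The only value is $\phi(e_{ij},d_j)\in ka_i$. The triple $(e_{ij},d_j,b_i)$ gives $[b_i,\phi(e_{ij},d_j)]=0$, and $p_i\ne0$.

In every case, all the listed values vanish.
\end{proof}

\stmt{Corollary}\label{complete}
{\em For $s\in S(k)$, the map $\ad:\fg(s)\to\operatorname{Der}\fg(s)$ is bijective.}

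\begin{proof}
By Proposition~\ref{vanishing} with $q=0,1$, it suffices to consider degree $0$. Injectivity follows from Lemma~\ref{graded}(b). By the same lemma, after subtracting an inner derivation, we may assume that a given derivation $D$ of degree $0$ kills $N(s)$. Then $Dh$ commutes with $N(s)$ for each $h\in\ft(s)$, so $Dh=0$.
\end{proof}

\stmt{Proposition}\label{lift}
{\em Let $A$ be an Artin local ring, $\fa\subset\fm$ an ideal with $\fm\fa=0$, and $s\in S(A/\fa)$. Every Lie bracket $\mu$ on $A^n$ lifting that of $\fg(s)$ is carried to that of $\fg(\tilde s)$, for some lift $\tilde s\in S(A)$, by a change of basis congruent to $1$ modulo $\fa$.}

\begin{proof}
Grade $A^n$ by means of the basis of $\fg$, and write $\mu=\sum_\lambda\mu_\lambda$. For $\lambda\ne0$, the component $\mu_\lambda$ has coefficients in $\fa$. Since $\fm\fa=0$, the degree $\lambda$ part of the Jacobi identity says that $\mu_\lambda$ is a $2$-cocycle of the special fiber, with coefficients in the $k$-vector space $\fa$. By Proposition~\ref{vanishing} it is a coboundary. So a change of basis $1+\psi$, with $\psi$ having coefficients in $\fa$, makes $\mu$ graded.

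The summands of nonzero degree now form an ideal. By Lemma~\ref{graded}(a), we may identify it with $N(\tilde s)$. The degree $0$ part $\ft'$ acts on it by derivations, so Lemma~\ref{graded}(b) gives a homomorphism of Lie algebras $\ft'\to\ft(\tilde s)$ compatible with the two actions. This map is the identity modulo $\fa$, hence an isomorphism. Together with the identity of $N(\tilde s)$, it carries $\mu$ to the bracket of $\fg(\tilde s)$.
\end{proof}

It remains to recover the configuration from the Lie algebra.

\stmt{Proposition}\label{torelli}
{\em Let $A$ be a local ring and $s,s'\in S(A)$. If $\fg(s)\cong\fg(s')$, then $s=s'$.}

\begin{proof}
After a faithfully flat local extension, we may assume that $k$ is infinite. Let $f:\fg(s)\to\fg(s')$ be an isomorphism. The derived algebra is $N$, so $f$ induces an automorphism $\bar f$ of $\ft\otimes A$. Call $h\in\ft\otimes A$ {\em regular} if the values of the roots on $h$ are nonzero and pairwise distinct modulo $\fm$. Choose $h$ such that $h$ and $h'=\bar f(h)$ are both regular, and write $f(h)=h'+x$ with $x\in N(s')$.

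Suppose $x\in N(s')^r$. Since $\ad h'$ is bijective on $N(s')^r$, there is a $y\in N(s')^r$ with $[h',y]=x$. Conjugation by $1+y\in E(s')$ carries $h'+x$ into $h'+N(s')^{r+1}$. After at most three such steps, we may assume that $f(h)=h'$.

For any scalar $c$, the operator $\ad h'-c$ is invertible on all but at most one of the graded pieces. The same holds for $\ad h-c$. Hence $f$ preserves the degree $0$ piece and permutes the root spaces. The root spaces can be described intrinsically.
\begin{itemize}
\item $V$ is the only one of rank $3$.
\item The pairs whose bracket is a nonzero submodule of $V$ are the pairs $\{Aa_i,Ab_i\}$.
\item Those that do not commute with $V$ are the $Ac_j$.
\end{itemize}
So $f$ preserves $V$ and induces permutations $\sigma$ of $I$ and $\tau$ of $J$. They preserve $R$, because $(i,j)\in R$ exactly when $c_j$ commutes with both $a_i$ and $b_i$. Now $f(p_i(s))$ is a unit multiple of $p_{\sigma(i)}(s')$, and hence of $p_i(s')$ by Proposition~\ref{staudt}(c). The standard frame shows that $f$ is a scalar on $V$. Thus $p_i(s)$ and $p_i(s')$ are proportional for all $i$, and $s=s'$ by Proposition~\ref{staudt}(b).
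\end{proof}

\topic{Proof of L1a and L1b}
Let $A$ be Artin local and $s\in S(k)$. By Proposition~\ref{lift} and induction on the length of $A$, every deformation of $\fg(s)$ over $A$ comes from a lift of $s$. That lift is unique by Proposition~\ref{torelli}. The stated properties of the fibers follow from Section~\ref{construction} and Corollary~\ref{complete}. This proves {\bf L1a}.

Consider the morphism
$$\rho:\GL_n\times S\to\cL_n,\qquad(\gamma,s)\mapsto\gamma\cdot\fg(s).$$
Proposition~\ref{lift} and the smoothness of $\GL_n$ show that $\rho$ has the lifting property for small extensions of Artin local rings. As both schemes are of finite type over $\Z$, the morphism $\rho$ is smooth. Its image $U$ is therefore open.

The fiber product of $\rho$ with itself has two maps to $S$. By Proposition~\ref{torelli} they agree on every local ring, so they are equal. By flat descent, the projection $\GL_n\times S\to S$ factors as $\pi\circ\rho$ for a unique $\pi:U\to S$. This morphism is invariant and surjective. It is smooth because $\pi\circ\rho$ is smooth and $\rho$ is smooth and surjective onto $U$. Its fiber over a geometric point $s$ is the image of $\GL_n\times\{s\}$, which is one orbit. This proves {\bf L1b}. \qed

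\section{From solvable Lie algebras to the rest of Theorem~\ref{main}}

\topic{Proof of L2}
Let $G=E^\times/\mathbb G_m=T\ltimes(1+N)$, where $T$ is the split torus with character group $Q$. This is a smooth affine group scheme over $S$ with connected solvable fibers, and its Lie algebra is $\fg$.

\stmt{Lemma}\label{adjoint}
{\em For $A$ Artin local and $s\in S(A)$, the homomorphism $\Ad:G(s)\to\Aut\fg(s)$ is an open immersion.}

\begin{proof}
Consider a small extension of Artin local $A$-algebras, with kernel $\fa$. The points of $G(s)$ that are trivial modulo $\fa$ are given by the Lie algebra of the fiber, tensored with $\fa$. The corresponding points of $\Aut\fg(s)$ are given by its derivations, tensored with $\fa$. Corollary~\ref{complete} identifies the two. Since $G(s)$ is smooth, it follows that $\Ad$ is \'etale.

It remains to check injectivity on geometric points. Suppose that $t(1+y)$ acts trivially, with $t\in T$ and $y\in N$. Then $y$ commutes with a regular element of $\ft$, so $y=0$. Hence every root is trivial on $t$, and $t=1$.
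\end{proof}

Let $s\in S(k)$, and let $\mathcal G$ be a deformation of $G(s)$ over $A$. It is smooth over $A$, and by {\bf L1a} its Lie algebra is isomorphic, as a deformation, to $\fg(\tilde s)$ for a unique lift $\tilde s$. The adjoint representation $\mathcal G\to\Aut\fg(\tilde s)$ is the given one on the special fiber. By Lemma~\ref{adjoint}, it factors through the open subgroup $G(\tilde s)$. The resulting map $\mathcal G\to G(\tilde s)$ is a morphism of flat $A$-schemes that is an isomorphism on special fibers, so it is an isomorphism. \qed

\topic{Proof of L3}
In characteristic $p$, the $p$th power map of $E$ descends to $\fg$ and makes it a restricted Lie algebra. Let $A$ be an Artin local $\F_p$-algebra and $\tilde s\in S(A)$. By Corollary~\ref{complete}, $\ad$ is injective on $\fg(\tilde s)$ modulo $\fm$, and hence injective. So the identity $\ad(x^{[p]})=(\ad x)^p$ shows that the restricted structure is unique, and that every isomorphism of Lie algebras respects it. Thus {\bf L3} follows from {\bf L1a}. \qed

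\topic{Proof of L4}
We replace the torus by a semisimple algebra. Over $S_\Q$, let
$$P=\mathfrak{sl}_4^{\,\Omega}\oplus(N\otimes\operatorname{Mat}_4)\ \subset\ E\otimes\operatorname{Mat}_4,$$
with the commutator bracket. Write $W_x$ for the standard representation of the factor indexed by $x$. The summand $N_{xy}\otimes\operatorname{Mat}_4$ is then $N_{xy}\otimes\Hom(W_y,W_x)$. It has no invariants, so the fibers of $P$ are perfect.

Let $k$ have characteristic $0$, let $s\in S(k)$, and let $\mathcal P$ be a deformation of $P(s)$ over $A$. Choose a coefficient field $k\subset A$, and put $\fs=\mathfrak{sl}_4(k)^\Omega$. The ideal $\fm\mathcal P$ is nilpotent. By the Levi--Malcev theorem, the inclusion $\fs\subset P(s)$ lifts to $\mathcal P$, uniquely up to automorphisms $\exp\ad x$ with $x\in\fm\mathcal P$. Decomposing into isotypic components gives
$$\mathcal P=(\fs\otimes_kA)\oplus\bigoplus_{x<y}N'_{xy}\otimes\Hom(W_y,W_x),$$
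where $N'_{xy}$ is a free $A$-module lifting $N_{xy}(s)$.

The bracket is equivariant for $\operatorname{SL}_4^\Omega$, whose center acts on the summand indexed by $x<y$ through $\alpha_{xy}$ modulo $4$. If $\alpha,\beta,\gamma$ are roots or $0$, the coordinates of $\gamma-\alpha-\beta$ have absolute value at most $3$. So the bracket is $Q$-graded. Moreover, every equivariant map
$$\Hom(W_y,W_x)\otimes\Hom(W_z,W_y)\to\Hom(W_z,W_x)\qquad(x<y<z)$$
is a multiple of composition. The bracket therefore comes from products $N'_{xy}\times N'_{yz}\to N'_{xz}$, and the Jacobi identity says that they are associative. Their commutator is a graded deformation of the Lie algebra $N(s)$, and it determines them. Lemma~\ref{graded}(a), with $\fa=\fm$, now shows that $\mathcal P$ is isomorphic as a deformation to $P(\tilde s)$ for some lift $\tilde s$.

Finally, suppose that $P(\tilde s)$ and $P(\tilde s')$ are isomorphic as deformations. By the uniqueness part of the Levi--Malcev theorem, we may take the isomorphism to be the identity on $\fs$. It then induces a graded isomorphism $N(\tilde s)\to N(\tilde s')$. This sends each $p_i(\tilde s)$ to a unit multiple of $p_i(\tilde s')$, so it is a scalar on $V$. Hence $\tilde s=\tilde s'$ by Proposition~\ref{staudt}(b). \qed

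\end{document}
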